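\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Lb}{\Lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Bases, generators and successive minima}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Euclidean lattices, successive minima, bases, generating sets, codes}

\begin{abstract}
We determine how much longer a basis of an $n$-dimensional lattice may have to be than a system of independent vectors, or than a system of generators. The largest ratio between the least product of the norms of a basis and the product of the successive minima has an $n$-th root of exact order $n/4^{\log^*n}$, where $\log^*$ is the iterated logarithm. A lattice generated by vectors of norm at most $1$ has a basis of vectors of norm $O(\log n/\log\log n)$. This is optimal, even for lattices generated by their minimal vectors. Both results have sharp analogues for arbitrary symmetric convex bodies.
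\end{abstract}
\maketitle

\section{Introduction}

Let $\Lb$ be a lattice in a Euclidean space $E$ of dimension $n$. We call $\|x\|$ the \emph{length} and $N(x)=\|x\|^2$ the \emph{norm} of a vector $x$. The size of $\Lb$ can be measured by independent vectors, by generators or by bases. Following Martinet \cite{Ma}, we consider the quotient
$$\frac{N(e_1)\cdots N(e_n)}{\det(\Lb)}\,,$$
where $\det(\Lb)$ is the determinant of a Gram matrix. Its minimum is denoted by $M(\Lb)$ when the $e_i$ are independent vectors of $\Lb$, and by $H_b(\Lb)$ when they form a basis. To define $H_g(\Lb)$, one takes its maximum over the independent systems contained in a finite generating set, and then the minimum over all such sets. Put
$$Q_b=H_b/M\quad\text{and}\quad Q_g=H_g/M,$$
so that $1\le Q_g\le Q_b$. The classical estimate comes from Korkine--Zolotareff reduction.

\begin{theorem}[\cite{LLS}]\label{thLLS}
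If $(e_1,\dots,e_n)$ is a frame of successive minima of $\Lb$, then $\Lb$ has a basis such that $N(b_i)\le\frac{i+3}4N(e_i)$ for all $i$. In particular $Q_b(\Lb)^{1/n}=O(n)$.
\end{theorem}

Martinet \cite{Ma} proved that the maximum of $Q_b$ and of $Q_g$ is $n/4$ for $4\le n\le8$. He conjectured that in every dimension these maxima are attained on \emph{well-rounded} lattices, those having $n$ independent minimal vectors. Particular kinds of reduced bases have since been studied by Regavim \cite{Re} and Li \cite{Li}.

Our first theorem gives the true order of both maxima. Let $\log^*n$ be the number of times the logarithm must be applied to $n$ to reach a value at most $1$.

\begin{theorem}\label{thA}
There are absolute constants $c,C>0$ such that, for all large $n$:
\begin{enumerate}
\item Every $n$-dimensional lattice satisfies $Q_b(\Lb)\le\big(Cn/4^{\log^*n}\big)^n$.
\item Some well-rounded $n$-dimensional lattice satisfies
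$$Q_b(\Lb)\ge Q_g(\Lb)\ge\big(cn/4^{\log^*n}\big)^n.$$
\end{enumerate}
\end{theorem}

Thus the bound for $Q_b$ given by Theorem~\ref{thLLS} is too large by a superexponential factor, and Martinet's conjecture holds up to a factor $e^{O(n)}$. It also follows that the bound $Q_b\le(5/4)^{n-4}$ stated in \cite[Theorem~1.2]{Ma} fails for large $n$. The inequality of van der Waerden behind that statement concerns a single vector of a reduced basis, not the product; see \cite{Re}.

\smallskip

In Theorem~\ref{thA}\,(2), as for centred cubic lattices, bases are long because all generating sets are long. It remains to compare bases with generators. A result of Conway and Sloane, completed by Martinet and Sch\"urmann, shows that they do differ.

\begin{theorem}[\cite{CS}, \cite{MS}]
Lattices which are generated by their minimal vectors but have no basis of minimal vectors exist exactly in dimensions $n\ge10$.
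\end{theorem}

If $\Lb$ is generated by vectors of norm at most $1$, then Theorem~\ref{thLLS} yields a basis of vectors of norm $O(n)$. We know of no earlier bound of smaller order, and of no earlier proof that the bound must tend to infinity. Our second theorem determines its order. Throughout the paper we set
$$K=\frac{\log n}{\log\log n}\,.$$

\begin{theorem}\label{thB}
There are absolute constants $c,C>0$ such that, for all large $n$:
\begin{enumerate}
\item Every $n$-dimensional lattice generated by vectors of norm at most $1$ has a basis of vectors of norm at most $CK$.
\item There is an $n$-dimensional lattice of minimum $1$, generated by its minimal vectors, in which every basis contains at least $(1-C/K)\,n$ vectors of norm at least $cK$.
\end{enumerate}
\end{theorem}

In particular, on lattices generated by their minimal vectors, where $Q_g=1$, the supremum of $Q_b^{1/n}$ has exact order $\log n/\log\log n$.

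For the length function attached to an arbitrary symmetric convex body, the counterpart of Theorem~\ref{thLLS} is the bound $\|b_i\|\le\max(1,i/2)\|e_i\|$ of Mahler and Weyl; see \cite[Chapter~V]{Ca}. We obtain sharp results in this setting too.

\begin{theorem}\label{thC}
Theorems~\ref{thA} and~\ref{thB} hold for lattices in normed spaces, with $N(x)$ replaced by $\|x\|$ and $4^{\log^*n}$ by $2^{\log^*n}$. The upper bounds hold in every normed space, and the examples lie in $\ell_1^n$.
\end{theorem}

We now describe the method. For Theorem~\ref{thA}\,(1) we put the successive minima in a random order and take a triangular basis. A basis vector can be long only if its denominator has increased recently. Each increase at least doubles the denominator, and large denominators shorten the later vectors. The balance between these two effects produces the iterated logarithm. The examples for both theorems are lifts of codes.

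Theorem~\ref{thB}\,(1) is proved in three steps. Random sums of generators first give a short generating set with $n+O(nK^{-1/10})$ elements. We then halve the excess repeatedly, until $n+1$ generators remain. Each halving needs long linear combinations. We make them congruent to short vectors by spending a few of the vectors already found, so that lengths do not accumulate. The last generator is removed by an argument of additive number theory.

\smallskip

Section~\ref{secback} contains conventions and the results we quote. Theorem~\ref{thA} is proved in Section~\ref{secmin}, Theorem~\ref{thB}\,(2) in Section~\ref{secex}, and Theorem~\ref{thB}\,(1) in Sections~\ref{secfirst} to~\ref{seclast}. All proofs are written so as to cover Theorem~\ref{thC}. Section~\ref{seccompl} contains some complements.

\section{Some background}\label{secback}

\subsection{Conventions}
We write $N(x)=\|x\|^\alpha$, where either $\alpha=2$ and $E$ is Euclidean, or $\alpha=1$ and $E$ is any normed space. In the examples, $E=\R^n$ and $N(x)=\sum|x_j|^\alpha$. In both cases $N(x+y)+N(x-y)\le2N(x)+2N(y)$. Hence independent symmetric random vectors $x_i$ satisfy
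\begin{equation}\label{eqtype}
\Ex\,N\Big(\sum x_i\Big)\le\sum\Ex\,N(x_i).
\end{equation}

All implied constants are absolute, and $n$ is assumed to be large. The letters $p$ and $q$ denote primes. We say that $q$ \emph{divides} a vector $x$ of a lattice $L$ if $x\in qL$. A vector is \emph{primitive} if no prime divides it. A \emph{primitive system} is a part of a basis. If $V$ is a primitive system of $\Lb$ and $x$ is primitive in $\Lb/\la V\ra$, then $V\cup\{x\}$ is again a primitive system. We use the same letter for a vector and for its images in quotients. The canonical basis of $\Z^k$ is denoted by $(\ve_j)$.

\subsection{Three classical results}
Besides standard tools, such as the inequalities of Chernoff and Hoeffding, we use the following facts.

\begin{prop}\label{proptransf}
If all non-zero vectors of $\Lb$ have length at least $\delta$, there are $n$ independent linear forms $\varphi$, integral on $\Lb$, such that $|\varphi(x)|\le n^{3/2}\delta^{-1}\|x\|$ on $E$.
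\end{prop}

This is Banaszczyk's transference theorem \cite{Ba}, which gives the factor $n$ in the Euclidean case, combined with John's theorem.

\begin{prop}\label{propjac}
Given $t\ge1$ distinct primes and one residue class modulo each of them, some positive integer of size $O(t^3)$ lies in none of these classes.
\end{prop}

By the Chinese remainder theorem, this is a weak form of Iwaniec's bound \cite{Iw} for Jacobsthal's function.

\begin{prop}[\cite{DGM}; {\cite[Chapter~5]{AK}}]\label{propRM}
For $h\ge\alpha$, the characteristic functions of the $\alpha$-dimensional affine subspaces of $\F_p^h$ span over $\F_p$ the Reed--Muller code of polynomial functions of degree at most $(h-\alpha)(p-1)$. This code has minimum weight $p^\alpha$. Its codimension is the number of reduced monomials of degree less than $\alpha(p-1)$.
\end{prop}

\section{Bases and successive minima}\label{secmin}

In this section we set $\theta=2^\alpha$, $t_0=2$ and $t_{i+1}=\exp(t_i^3)$. Since $t_{i+1}\ge\exp(t_i)$ and $4t_{i+1}^3\le\exp(4t_i^3)$, we have $\log^*t_i=i+O(1)$.

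\subsection{Triangular bases}
Let $e_1,\dots,e_n$ be independent vectors of $\Lb$, and put $w_i=N(e_i)$. For a set $S$ of subscripts, let $E_S$ be the subspace spanned by the $e_l$ with $l\in S$. For $i\notin S$, let $h(i,S)$ be the largest integer which divides $e_i$ in $\Lb/(\Lb\cap E_S)$. If $S\subset S'$, then $h(i,S)$ divides $h(i,S')$.

\begin{lemma}\label{lemtri}
Let $\prec$ be a total order on the subscripts, and put $h_i=h(i,\{l:l\prec i\})$. For each $i$, let $S_i$ be an initial segment for $\prec$ such that $i\notin S_i$ and $h(i,S_i)=h_i$. Then $\Lb$ has a basis such that
$$N(b_i)\le w_i+\sum_{l\in S_i}w_l\,h_l^{-\alpha}\qquad(1\le i\le n).$$
\end{lemma}

\begin{proof}
Each set $\Lb\cap(e_i/h_i+E_{S_i})$ is non-empty. Any choice of one vector in each set is a triangular basis of $\Lb$. Fix one such choice $(b'_i)$, and write $b_i'=e_i/h_i+\sum_{l\in S_i}\gamma_le_l$.

Run through $S_i$ in decreasing order. By adding a multiple of $b'_l$, we can bring $\gamma_l$ into $[0,1/h_l]$ or into $[-1/h_l,0]$, as we please, without changing the coefficients already treated. If $\alpha=2$, choose the sign so that $\gamma_le_l$ has a non-positive scalar product with the sum of $e_i/h_i$ and the terms already treated. If $\alpha=1$, use the triangle inequality.
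\end{proof}

\subsection{A random ordering}

\begin{lemma}\label{lemtower}
Let $J\ge0$, and let $0=x_0\le x_1\le\cdots$ be a sequence which is eventually equal to $1$. Let $X$ have density $2x$ on $(0,1)$, and define $j$ by $x_j\le X<x_{j+1}$. Then
$$\Ex\,\Big(\frac{\theta^{J-j}}X+\log\Big(x_j+\frac1{t_J}\Big)\Big)$$
is bounded from above by an absolute constant.
\end{lemma}

\begin{proof}
Let $m\le J$ be the largest integer such that $x_l\le1/t_{J-l}$ for all $l\le m$. The first term has expectation
$$2\sum_{l\ge0}\theta^{J-l}(x_{l+1}-x_l)\le2\sum_{i\ge0}\frac{\theta^{i+1}}{t_i}+2\theta^{J-m}=O(1)+2\theta^{J-m},$$
as one sees by separating $l<m$ from $l\ge m$. The second term never exceeds $\log2$. This settles the case $m=J$.

Otherwise put $i=J-m-1$, so that $x_{m+1}>1/t_i$. With probability $t_i^{-2}$ we have $X\le1/t_i$. In that case $j\le m$, so that $x_j+1/t_J\le2/t_{i+1}$. The second term therefore has expectation at most $\log2-t_i$. Finally, $2\theta^{i+1}-t_i$ is bounded from above.
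\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}\,(1)]
Let $J$ be the largest integer such that $t_J\le\sqrt n$, and put $n'=n\theta^{-J}$. Then $J=\log^*n+O(1)$ and $n'\ge t_J$. Let $X_1,\dots,X_n$ be independent copies of $X$. Order the subscripts by increasing values of $w_iX_i$; almost surely there are no ties.

For $0\le x<1$, put $S_i(x)=\{l\ne i: w_lX_l\le w_ix\}$. The function $x\mapsto h(i,S_i(x))$ is a right-continuous step function. It does not depend on $X_i$, and it at least doubles at each jump. Let $j_i$ be the number of its jumps in $(0,X_i]$. Let $Y_i$ be the position of the last of them, with $Y_i=0$ if there is none. Then $h_i=h(i,S_i(Y_i))\ge2^{j_i}$.

Apply Lemma~\ref{lemtri} with $S_i=S_i(Y_i)$. For $l\in S_i$ we have $w_l\le w_iY_i/X_l$. With $Z=\frac1n\sum_l\theta^{J-j_l}/X_l$, we thus obtain
$$\frac{N(b_i)}{w_i}\le1+n'Y_iZ\le n'\Big(Y_i+\frac1{t_J}\Big)e^Z.$$
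Consequently
$$\log\prod_i\frac{N(b_i)}{w_i}\le n\log n'+\sum_i\Big(\frac{\theta^{J-j_i}}{X_i}+\log\Big(Y_i+\frac1{t_J}\Big)\Big).$$
Lemma~\ref{lemtower} applies to the $i$-th term, conditionally on the $X_l$ with $l\ne i$. Hence the sum is at most a constant times $n$ for some outcome. It remains to take for $(e_i)$ a frame of successive minima.
\end{proof}

\subsection{Lifts of nested binary codes}
The examples in \cite{Ma} lift a single binary code. We lift about $\log^*n$ nested codes, as in Construction~D of Barnes and Sloane \cite{BS}.

\begin{proof}[Proof of Theorem~\ref{thA}\,(2)]
Now let $J$ be the largest integer such that $4t_{J-1}^8\le n$. Again $J=\log^*n+O(1)$. Put $\delta_j=t_{J-j}^{-8}$ for $1\le j\le J$.

The binary entropy of $\delta$ is at most $2\sqrt\delta$. The Gilbert--Varshamov bound therefore gives linear binary codes of length $n$, minimum weight at least $\delta_jn$ and codimension at most $2n\sqrt{\delta_j}$. Intersecting the first $j$ of them, we obtain codes $\cC_1\supset\dots\supset\cC_J$, where $\cC_j$ has minimum weight at least $\delta_jn$ and codimension $r_j\le4nt_{J-j}^{-4}$.

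As $\mathrm{SL}_n(\Z)$ maps onto $\mathrm{GL}_n(\F_2)$, there is a basis $(f_i)$ of $\Z^n$ whose first $n-r_j$ vectors reduce to a basis of $\cC_j$, for every $j$. Let $\nu_i$ be the number of $j$ such that $i\le n-r_j$. Let $\Lb$ be the lattice with basis $(2^{-\nu_i}f_i)$.

If $x\in\Lb$ has order $2^j>1$ modulo $\Z^n$, then $2^jx$ reduces to a non-zero word of $\cC_j$. Thus
$$N(x)\ge R_j:=\delta_jn\theta^{-j}.$$
With $R_0=1$, the choice of $J$ gives $1\le R_j/R_{j-1}\le t_{J-j+1}^8$ for $1\le j\le J$. In particular $\Lb$ has minimum $1$, and the $\ve_i$ are minimal vectors.

From any generating set of $\Lb$, extract $n$ vectors which form a basis of $\Lb/2\Lb$. They are independent, and they generate the $2$-group $\Lb/\Z^n$. The group $2^{j-1}(\Lb/\Z^n)$ needs $n-r_j$ generators. Hence at least $n-r_j$ of these vectors have order at least $2^j$, and so have norm at least $R_j$. Therefore
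$$\log Q_g(\Lb)\ge\sum_{j=1}^J(n-r_j)\log\frac{R_j}{R_{j-1}}\ge n\log R_J-32n\sum_{i\ge0}\frac1{t_i}\,.$$
Since $R_J=2^{-8}n\theta^{-J}$, the result follows.
\end{proof}

\section{Lattices generated by their minimal vectors}\label{secex}

In this section we prove Theorem~\ref{thB}\,(2). We adjoin to $\Z^n$ vectors with many different prime denominators. Regavim \cite{Re} used one such vector per prime to lengthen Minkowski-reduced bases. Here each prime will constrain almost all the vectors of every basis.

\subsection{The blocks}
Consider the primes $p$ such that $11\le p\le\frac1{20}\log n$. By Chebyshev's estimates, their number $\kappa$ has order $K$, and their product $P$ is at most $n^{1/10}$. Put $h=\lceil2\log\log n\rceil$ and $b=\max p^h=n^{o(1)}$.

For each $p$ we choose $\lfloor n/p^h\rfloor$ disjoint subsets of $\{1,\dots,n\}$, called \emph{$p$-blocks}, and we identify each of them with $\F_p^h$. In a family of blocks, a \emph{contact} is a pair made of a block and of one of its points which also lies in another block of the family.

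\begin{lemma}\label{lemblocks}
The blocks can be chosen so that every family of $w$ blocks, with $1\le w\le n^{1/4}$, has fewer than $4w$ contacts.
\end{lemma}

\begin{proof}
Choose the $p$-blocks uniformly at random, independently for the different primes. Reveal the points of $w$ given blocks one at a time. Each point repeats an earlier one with conditional probability at most $2wb/n$. Now $4w$ contacts require at least $2w$ repetitions. This has probability at most $\binom{wb}{2w}(2wb/n)^{2w}\le(eb^2w/n)^{2w}$. There are at most $n$ blocks in all, and $\sum_{1\le w\le n^{1/4}}(e^2b^4w^2/n)^w<1$.
\end{proof}

\subsection{The lattice}
Let $\Lb$ be generated by the $\ve_j$ and by the vectors $\frac1p\sum_{j\in F}\ve_j$, where $F$ is an $\alpha$-dimensional affine subspace of a $p$-block. All these generators have norm $1$.

We have $\Lb/\Z^n\simeq\bigoplus_p\cC_p$, where $\cC_p\subset\F_p^n$ is a direct sum of Reed--Muller codes, one on each $p$-block. By Proposition~\ref{propRM}, the codimension of $\cC_p$ is at most
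$$b+\frac n{p^h}\binom{2p+h}h=b+n\prod_{i=1}^h\Big(\frac1p+\frac2i\Big)=O(n2^{-h}),$$
which is less than $n/\kappa$. For $x\in\Lb$, let $t(x)$ be the number of primes $p$ for which the component of $x$ in $\cC_p$ is non-zero.

\begin{lemma}\label{lemnorm}
Every non-zero $x\in\Lb$ satisfies $N(x)\ge\max(1,t(x)/2)$.
\end{lemma}

\begin{proof}
We may assume that $x\notin\Z^n$. Call a $p$-block \emph{active} if the component of $x$ in $\cC_p$ is non-zero on it. Let $w\ge t(x)$ be the number of active blocks. If some component of $x$ is non-zero at a point $j$, then $|x_j|\ge1/P$. If only the $p$-component is non-zero there, then $|x_j|\ge1/p$.

Suppose that $w>n^{1/4}$. A point lies in at most $\kappa$ blocks, so that $N(x)\ge w/(\kappa P^2)\ge\kappa$.

Suppose that $w\le n^{1/4}$. Each active $p$-block has at least $p^\alpha$ points at which the $p$-component is non-zero. Each of these points contributes at least $p^{-\alpha}$ to $N(x)$, unless it gives a contact. By Lemma~\ref{lemblocks}, $N(x)\ge w-4w/11\ge w/2$. If $w=1$, there is no contact and $N(x)\ge1$.
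\end{proof}

Thus $\Lb$ has minimum $1$ and is generated by its minimal vectors. A basis $(b_i)$ of $\Lb$ spans each $\cC_p$, so at most $n/\kappa$ of its vectors have a zero $p$-component. Hence $\sum_i(\kappa-t(b_i))\le n$. All but at most $2n/\kappa$ of the $b_i$ therefore satisfy $t(b_i)\ge\kappa/2$, and then $N(b_i)\ge\kappa/4$. This proves Theorem~\ref{thB}\,(2).\qed

\section{A large primitive system}\label{secfirst}

We now begin the proof of Theorem~\ref{thB}\,(1).

\subsection{A crude bound for the index}
It is enough to find a basis of vectors of length $O(K^{1/\alpha})$ under the following hypothesis, which is in force until the end of Section~\ref{seclast}.

\smallskip
\noindent(H) \emph{The lattice $\Lb$ is generated by the set $S$ of its vectors of length at most $1$, and its non-zero vectors have length at least $n^{-2}$.}
\smallskip

Indeed, suppose that a shortest non-zero vector $v$ has length less than $n^{-2}$. Consider $\Lb/\Z v$ in the quotient space $E/\R v$, which is Euclidean if $E$ is. This lattice is generated by vectors of length at most $1$. Any basis of it can be lifted to $\Lb$ with an increase of at most $n^{-2}$ in each length, and $v$ completes the lifts to a basis. We repeat this until (H) holds or the dimension falls below a fixed bound. In the latter case Lemma~\ref{lemtri} suffices. The total increase is less than $\sum j^{-2}<2$, and $K$ increases with $n$ for large $n$.

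\smallskip

Call a vector of $\Lb$ \emph{moderate} if its length is at most $n$. A \emph{moderate quotient} is a lattice $L=\Lb/(\Lb\cap F)$, where $F$ is a subspace spanned by moderate vectors. For independent vectors $x_1,\dots,x_j$ of $L$, the \emph{defect} $d_q$ is $j$ minus their rank in $L/qL$. The prime $q$ is \emph{singular} for the system if $d_q>0$. A prime which divides an integral combination of the $x_i$ having a coefficient equal to $1$ is singular. We set
$$T=8n\log n.$$

\begin{lemma}\label{lemcrude}
Let $x_1,\dots,x_j$ be moderate vectors which are independent in a moderate quotient $L$. Then the torsion subgroup of $L/\la x_1,\dots,x_j\ra$ has order at most $n^{5n}$, and $\sum_qd_q\le T$. In particular there are at most $T$ singular primes, and some $x_i$ is divisible in $L$ by at most $T/j$ primes.
\end{lemma}

\begin{proof}
Adjoin to the $x_i$ a basis of $F$ made of moderate vectors. Every element of the torsion subgroup has a representative in the parallelotope built on this system. These representatives have length at most $n^2$ and mutual distances at least $n^{-2}$. Comparing volumes, we see that there are at most $(1+2n^4)^n\le n^{5n}$ of them. The order of the group is divisible by $\prod q^{d_q}$, which bounds $\sum d_q$. Finally, $q$ divides at most $d_q$ of the $x_i$.
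\end{proof}

\subsection{Grouping generators}
The next lemma uses the unique-neighbour property of sparse random graphs, familiar from expander codes \cite{SS}.

\begin{lemma}\label{lemgroup}
Let $L$ be a moderate quotient of rank $r$, generated by moderate vectors $x_1,\dots,x_m$. Let $A\le m$ be a positive integer. Then $L$ is generated by at most $3m/A+O(A^2(r+\log n))$ vectors, each of which is a sum of at most $8A$ of the $x_j$, with repetitions allowed.
\end{lemma}

\begin{proof}
Throw each subscript eight times, independently and uniformly, into $\lceil m/A\rceil$ boxes. Let $W$ be a set of $w$ subscripts, with $1\le w\le m/(256A^2)$. If no box receives exactly one of the $8w$ throws of $W$, then at least $4w$ of them fall into a box already hit by $W$. This has probability at most $2^{8w}(8wA/m)^{4w}$. The sum of these probabilities over all $W$ is at most
$$\sum_w\big(2^{20}eA^4w^3/m^3\big)^w\le\sum_{w\ge1}(e/16)^w<1.$$
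So we may assume that for every such $W$, some box receives exactly one throw of $W$.

This property survives when we split the boxes into boxes of at most $8A$ throws. There are then at most $3m/A$ boxes. Let $Y$ be the list of the sums of the $x_j$ over the boxes. A non-zero homomorphism $L\to\F_q$ which vanishes on $Y$ must be non-zero on more than $m/(256A^2)$ of the $x_j$.

Add $r$ independent vectors $x_j$ to $Y$. Then $Y$ spans $L/qL$ for all but at most $T$ primes. Next add vectors $x_j$ chosen uniformly at random. As long as $L/qL$ is not spanned, each of them raises the rank modulo $q$ with probability at least $1/(256A^2)$. After $O(A^2(r+\log n))$ draws, Chernoff's inequality bounds the probability of failure by $n^{-2}$ for each of these primes. Since $T<n^2$, some outcome generates $L$.
\end{proof}

\subsection{Random sums of generators}

\begin{prop}\label{propfirst}
There are a primitive system $V$ of at least $n/2$ vectors and a set $Y$ of $O(nK^{-1/10})$ vectors, all of length $O(K^{1/\alpha})$, such that $V\cup Y$ generates $\Lb$.
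\end{prop}

\begin{proof}
Fix a set $S_0\subset S$ of $n$ independent vectors. Put $\kappa=\lceil100K\rceil$, so that $\lceil\kappa/4\rceil!>n^{20}$. We start from $V=\emptyset$ and add one vector at a time, as long as the rank $r$ of $L=\Lb/\la V\ra$ exceeds $nK^{-9/10}$.

At a given step, let $G=L/\la S_0\ra$, a group of order at most $n^{5n}$. Put $\Delta_q=\dim G/qG$. Let $\Sigma$ consist of the $\kappa$ prime divisors of $|G|$ with the largest $\Delta_q$, or of all the prime divisors if there are fewer than $\kappa$. We shall find a vector $b$ with the following properties:
\begin{enumerate}
\item[(a)] $N(b)=O(K)$;
\item[(b)] $b\notin qG$ for at least a quarter of the primes $q\in\Sigma$;
\item[(c)] $b$ is primitive in $L$.
\end{enumerate}

Assume that this has been done at all earlier steps. We claim that
\begin{equation}\label{eqsigma}
\Delta_q\le r/2\quad\text{for all }q\notin\Sigma.
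\end{equation}
If $r\ge n/2$, a counterexample would give $|G|\ge(\kappa!)^{n/4}>n^{5n}$. On the other hand, by (b), each step with $|\Sigma|=\kappa$ divides $|G|$ by more than $n^{20}$. There are thus at most $n/4$ such steps, and they come first. So if $r<n/2$, then $\Sigma$ contains all the prime divisors of $|G|$. This proves \eqref{eqsigma}.

\smallskip

\emph{Construction of $b$.} For $q\in\Sigma$, choose $X_q\subset S$ forming a basis of $G/qG$. Choose $f_1,\dots,f_r\in S_0$ independent in $L$, and split them into two nearly equal halves. Take the following independent random variables:
\begin{itemize}
\item for $q\in\Sigma$, a uniform element $x_q$ of $X_q\cup\{0\}$ and a uniform sign $\sigma_q$;
\item for $s\in S_0$, a number $\xi_s$ equal to $1$ or to $-1$ with probability $K/2n$ each, and to $0$ otherwise;
\item a uniform element $f$ of the first half and a uniform element $f'$ of the second half.
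\end{itemize}
Put
$$w=\sum_{q\in\Sigma}\sigma_qx_q+\sum_{s\in S_0}\xi_ss\quad\text{and}\quad b=w+f+f'.$$
By \eqref{eqtype}, we have $N(w)\le10(\kappa+K)$ with probability at least $9/10$. In that case (a) holds and $w$ is moderate.

For $q\in\Sigma$, the possible values of $x_q$ are distinct modulo $qG$. Hence
\begin{equation}\label{eqserve}
\Pr(b\in qG)\le\frac1{\Delta_q+1}\le\frac12\,.
\end{equation}
By Markov's inequality, (b) holds with probability at least $1/3$. It now suffices to show that the event ``$w$ is moderate and (c) fails'' has probability $o(1)$.

Let $d_q$ be the defects of $f_1,\dots,f_r$. Let $\cQ$ be the set of primes with $d_q\ge n/\log^5n$. Then $|\cQ|\le8\log^6n$.

\smallskip

\emph{Primes in $\cQ$.} If $\Delta_q>r/2$, then \eqref{eqsigma} and \eqref{eqserve} give $\Pr(b\in qL)\le2/r$. Otherwise $S_0$ contains at least $r/2$ vectors which are independent modulo $qL$. Once all the other variables are fixed, the condition $b\in qL$ determines their coefficients $\xi_s$ modulo $q$. Thus
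$$\Pr(b\in qL)\le(1-K/n)^{r/2}\le\exp(-K^{1/10}/2).$$
The sum of these probabilities over $\cQ$ is $o(1)$.

\smallskip

\emph{The other primes.} Fix a moderate value of $w$. If $w=0$ in $L$, every prime dividing $b$ is singular for $(f_i)$. If $w\ne0$ in $L$, exchange a suitable $f_{i_0}$ for $w$ so as to keep an independent system. The event $f_{i_0}\in\{f,f'\}$ has probability $O(1/r)$. Outside this event, every prime dividing $b$ is singular for the new system. In both cases we need only consider a set of at most $T$ primes, which does not depend on $f$ and $f'$.

Fix such a prime $q\notin\cQ$, and a maximal subset of the $f_i$ which is independent modulo $qL$. Consider the pairs $(f,f')$ for which $q$ divides $b$. At most one has both members in the subset, at most $d_q$ have exactly one member in it, and at most $d_q^2$ have none. The total number of bad pairs is therefore at most
$$T+2\sum_{q\notin\cQ}d_q^2\le T+\frac{2Tn}{\log^5n}=o(r^2).$$
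This proves that $b$ exists.

\smallskip

When the process stops, we have $r\le nK^{-9/10}$, and $\Sigma$ contains all the prime divisors of $|G|$. So $L$ is generated by $S_0$ and the sets $X_q$. These are at most $n+\kappa r=O(nK^{1/10})$ vectors of $S$. Lemma~\ref{lemgroup} with $A=\lceil K^{1/5}\rceil$ now gives $Y$.
\end{proof}

\section{Down to $n+1$ generators}\label{secsecond}

\subsection{An addition chain}
Let $k$ be a positive integer with $k=O(nK^{-1/10})$, and put $\ell=\lfloor(n/k)^{1/12}\rfloor$. We have $n/k\ge(\log n)^{1/11}$. Hence $\ell$ tends to infinity with $n$, uniformly in $k$, and
\begin{equation}\label{eqT}
T/k\le8(n/k)^{12}\le\ell^{145}.
\end{equation}
The proof of the next lemma is a sample compression argument, in the sense of Littlestone and Warmuth; see \cite{FW}.

\begin{lemma}\label{lemlist}
There is a list $Z$ of $k\ell^3$ non-zero vectors of $\Z^k$, each a sum of at most $\ell^2$ vectors $\ve_j$, with the following property. If $q$ is a prime and a subgroup $H\supset q\Z^k$ omits at least $k/\sqrt\ell$ of the $\ve_j$, then $H$ contains a proportion at most $1/q+3/\ell$ of $Z$.
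\end{lemma}

\begin{proof}
Let $\mu$ be the law of $\sum_{i=1}^\ell\tau_i\ve_{j_i}$, where the $\tau_i\in\{1,\dots,\ell\}$ and the $j_i\in\{1,\dots,k\}$ are uniform and independent. Let $H$ be as in the statement. Except with probability at most $e^{-\sqrt\ell}$, some $\ve_{j_i}$ lies outside $H$. Membership in $H$ then confines $\tau_i$ to at most one class modulo $q$. Hence $\mu(H)\le1/q+2/\ell$.

Let $Z$ consist of $k\ell^3$ independent samples from $\mu$. Put $d=\lfloor k(1+2\log_2\ell)\rfloor$, so that $d\le|Z|/2\ell$. The group generated by any set of samples is generated by at most $d$ of them. Indeed, a maximal independent subset generates a subgroup of index at most $\ell^{2k}$, by Hadamard's inequality, and each further useful vector at least halves the index.

For a set $I$ of at most $d$ positions in the list, let $H_I$ be the group generated by the samples in these positions. By Hoeffding's inequality, the probability that more than $(\mu(H_I)+1/2\ell)|Z|$ of the other samples lie in $H_I$ is at most $e^{-k\ell/2}$. There are at most $(e\ell^3)^d=e^{O(k\log^2\ell)}$ sets $I$. So we may assume that none of these events occurs.

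The samples lying in $H$ generate some $H_I\subset H$. Their number is therefore at most $d+(\mu(H)+1/2\ell)|Z|\le(1/q+3/\ell)|Z|$.
\end{proof}

An \emph{addition chain} in $\Z^k$ is a sequence which begins with $\ve_1,\dots,\ve_k$, and in which each later term is the sum of two earlier terms, possibly equal. We fix an addition chain containing all the vectors
$$d\,\ell^iz,\qquad1\le d<\ell,\quad0\le i<\ell,\quad z\in Z\cup\{\ve_1,\dots,\ve_k\}.$$
Each $z$ requires at most $2\ell^2$ terms. We may thus assume that the chain has at most $k\ell^6\le\sqrt{nk}$ terms. A \emph{small sum} is a sum of $O(1)$ terms of the chain.

\begin{lemma}\label{lemprim}
Let $L$ be a moderate quotient. Let $\Z^k\to L$ be a homomorphism which maps each term of the chain to the class of a vector of length at most $\sqrt n$.
\begin{enumerate}
\item Suppose that the image has rank at least $\max(500,k/\sqrt\ell)$ in $L/qL$ for every $q$. Then for every moderate $y$ there is a small sum $z$ such that $y+z$ is primitive in $L$.
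\item Suppose that $k\le n^{1/30}$ and that the homomorphism is onto. If $L$ has rank at least $2$, then some small sum is primitive in $L$. If $L$ has rank $1$, then it is generated by two small sums.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume for the moment only that the rank modulo every prime is at least $\rho$, where $\rho\ge k/\sqrt\ell$. By Lemma~\ref{lemcrude} and \eqref{eqT}, some $z_0$ among the $\ve_j$ is divisible in $L$ by at most $T/\rho\le\ell^{150}$ primes. Choose $z_1,\dots,z_{200}$ independently and uniformly in $Z$. By Lemma~\ref{lemlist}, the probability that one of these primes divides all the $z_i$ is at most
$$\sum_{q\mid z_0}\Big(\frac1q+\frac3\ell\Big)^{200}\le\sum_q\Big(\frac3{2q}\Big)^{200}+\ell^{150}\Big(\frac9\ell\Big)^{200}<1.$$
So we can fix $z_0,\dots,z_{200}$ with no common prime divisor in $L$. We claim:

\smallskip
\noindent$(*)$ \emph{For any $x\in L$ and any set of at most $\ell^{150}$ primes, there is a small sum $z=\sum\tau_iz_i$ such that none of these primes divides $x+z$.}
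\smallskip

To see this, attach each prime to the last $z_i$ which it does not divide. Choose $\tau_0,\tau_1,\dots$ in turn. When $\tau_i$ is chosen, each prime attached to $z_i$ forbids at most one residue class. By Proposition~\ref{propjac} we can take $0\le\tau_i<\ell^{451}$. Writing $\tau_i$ in base $\ell$ shows that $z$ is a small sum.

\smallskip

(1) Take $\rho=\max(500,k/\sqrt\ell)$. Let $L'$ be the quotient of $L$ by its intersection with the subspace spanned by $y,z_0,\dots,z_{200}$. This is a moderate quotient, in which at least $\rho-202\ge\rho/2$ of the $\ve_j$ are independent. One of them, say $\ve$, is divisible in $L'$ by at most $2T/\rho\le\ell^{150}$ primes. Apply $(*)$ to these primes and to $x=y+\ve$. No other prime divides $y+\ve+z$, because its image in $L'$ is that of $\ve$. So the small sum $\ve+z$ has the required property.

(2) Here $k\le\sqrt\ell$ and $T+1\le\ell^{150}$. Thus $(*)$ holds, with $\rho=1$, for any set of at most $T+1$ primes.

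If $L$ has rank $1$, take $\ve$ among the $\ve_j$ with a non-zero image. By $(*)$, some small sum $z$ has no prime divisor in common with $\ve$. Then $\ve$ and $z$ generate $L$.

If $L$ has rank at least $2$, take $\ve,\ve'$ among the $\ve_j$ with independent images. By $(*)$, some small sum $z$ is divisible neither by $2$ nor by any singular prime of $(\ve,\ve')$. Then $z\ne0$ in $L$, so we may assume that $z$ and $\ve$ are independent. No prime divides both of them. A prime dividing $z+\tau\ve$ is singular for $(z,\ve)$, and each such prime forbids at most one class for $\tau$. Proposition~\ref{propjac} gives $\tau<\ell^{451}$ such that $z+\tau\ve$ is primitive.
\end{proof}

\subsection{Halving the excess}

\begin{prop}\label{propsecond}
The lattice $\Lb$ is generated by $n+1$ vectors $v_0,\dots,v_n$ of length $O(K^{1/\alpha})$ such that $v_2,\dots,v_n$ is a primitive system.
\end{prop}

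\begin{proof}
Start from the sets $V$ and $Y$ of Proposition~\ref{propfirst}. Let $\lambda=O(K^{1/\alpha})$ bound the lengths of their vectors. A vector of the original $V$ is called \emph{fresh} until it has been used as described below. Let $k$ be a power of $2$ such that $\max(2|Y|,\sqrt n)\le k=O(nK^{-1/10})$.

We proceed by stages, halving $k$ each time. At the start of each stage:
\begin{itemize}
\item $V$ is a primitive system of vectors of length $O(\lambda)$;
\item $Y$ consists of at most $k/2$ vectors of length at most $192\lambda$;
\item $V\cup Y$ generates $\Lb$.
\end{itemize}
A stage uses at most $\sqrt{nk}$ fresh vectors. All the stages together use $O(nK^{-1/20})$ of them, so the supply is never exhausted. Throughout, $L$ denotes $\Lb/\la V\ra$ for the current $V$.

Let $(u_i)$ be the addition chain in $\Z^k$. Attach a fresh vector $g_i$ to each term $u_i$. For $i>k$, write $u_i=u_{i'}+u_{i''}$ with $i',i''<i$, and replace $g_i$ in $V$ by $g_i-g_{i'}-g_{i''}$. This is a unitriangular change. Then remove $g_1,\dots,g_k$ from $V$.

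Now $g_1,\dots,g_k$ is a primitive system of $L$, and together with $Y$ it generates $L$. The homomorphism $\Z^k\to L$ which sends $\ve_i$ to $g_i$ sends every $u_i$ to $g_i$. Thus every small sum is represented by a vector of $\Lb$ of length $O(\lambda)$. We always use such representatives.

For each $y\in Y$ in turn, use Lemma~\ref{lemprim}\,(1) to find a vector $y+z$ which is primitive in $L$, and add it to $V$. Each addition lowers the rank of $\Z^k$ in $L/qL$ by at most $1$. This rank therefore stays at least $k/2$, and the lemma applies every time. Once all of $Y$ has been treated, the homomorphism $\Z^k\to L$ is onto.

Suppose first that $k>n^{1/30}$. Apply Lemma~\ref{lemprim}\,(1) with $y=0$, adding the resulting vectors to $V$, until the rank $r$ of $L$ is less than $\max(500,k/\sqrt\ell)$. Then $r+\log n=o(k)$. Apply Lemma~\ref{lemgroup} to $g_1,\dots,g_k$ with $A=24$. It gives $k/8+o(k)\le k/4$ generators of $L$, of length at most $192\lambda$. They form the set $Y$ for the next stage.

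At the first stage with $k\le n^{1/30}$, use instead Lemma~\ref{lemprim}\,(2) to enlarge $V$ until $L$ has rank $1$. Take for $v_0$ and $v_1$ two small sums which generate $L$.

Every vector constructed is a signed sum of a bounded number of vectors of the original $V\cup Y$, with a bound which does not depend on the stage. This proves the estimate for the lengths.
\end{proof}

\section{The last generator}\label{seclast}

In view of Proposition~\ref{propsecond}, the following statement completes the proof of Theorem~\ref{thB}\,(1).

\begin{prop}\label{proplast}
Let $v_0,\dots,v_n$ be moderate vectors which generate $\Lb$, and assume that $v_2,\dots,v_n$ is a primitive system. Then $\Lb$ has a basis of vectors $\sum y_jv_j$ with $y_j\in\Z$ and $\sum|y_j|=O(1)$.
\end{prop}

On $\R^{n+1}$ we write $|x|=\max|x_j|$, and we call $\sum|x_j|$ the \emph{weight} of $x$. Let $a$ generate the kernel of the map $\Z^{n+1}\to\Lb$ given by $y\mapsto\sum y_jv_j$. The vector $a$ is primitive. If $u\in\Z^{n+1}$ satisfies $u\cdot a=1$, then $\Z^{n+1}\cap u^\perp$ maps isomorphically onto $\Lb$. So it suffices to find such a $u$ for which $\Z^{n+1}\cap u^\perp$ has a basis of vectors of weight $O(1)$.

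\subsection{A random solution of $u\cdot a=1$}
Let $J\subset\{2,\dots,n\}$ consist of the $\lfloor n/3\rfloor$ subscripts with the smallest $|a_j|$. Put $R=n^{24}$.

\begin{lemma}\label{lemvalues}
There is $u\in\Z^{n+1}$ with $u\cdot a=1$ and $|u|\le3R$, such that $u\cdot y$ takes at least $R/7$ values on the vectors $y\in\{0,1\}^J$ of weight $25$.
\end{lemma}

\begin{proof}
The lattice $\Gamma=\Z^{n+1}\cap a^\perp$ consists of the vectors $(\varphi(v_j))_j$, where $\varphi$ is a linear form integral on $\Lb$. By (H) and Proposition~\ref{proptransf}, it contains $n$ independent vectors with $|\gamma|\le n^5$. By Lemma~\ref{lemtri}, it has a basis with $|\gamma|\le n^6$. Let $\Pi$ be the half-open parallelotope built on this basis. Its points satisfy $|x|\le n^7$.

For $\zeta\in a^\perp$, let $u(\zeta)$ be the unique vector of $\Z^{n+1}$ such that
$$\frac a{a\cdot a}+\zeta-u(\zeta)\in\Pi.$$
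Then $u(\zeta)\cdot a=1$, and $u(\zeta+\gamma)=u(\zeta)+\gamma$ for $\gamma\in\Gamma$.

Put $\sigma=\sum_{j\notin J}|a_j|$. By the choice of $J$, we have $\sigma\ge\sum_{j\in J}|a_j|$ and $\sigma>0$. Extend each $t\in\R^J$ to a vector $\xi(t)\in a^\perp$ by giving it the coordinates $-\sgn(a_j)\,\sigma^{-1}\sum_{i\in J}a_it_i$ for $j\notin J$. Then $|\xi(t)|=|t|$. The space $a^\perp$ is the direct sum of $\xi(\R^J)$ and of the subspace $W$ of its vectors which vanish on $J$. Let
$$\cB=\{\xi(t)+w:\ t\in\R^J,\ w\in W,\ |t|\le R,\ |w|\le R\}.$$
This convex body contains every $\zeta\in a^\perp$ with $|\zeta|\le R/2$. Moreover $|u(\zeta)|\le3R$ for $\zeta\in\cB$.

Let $\zeta$ be uniform in $\cB$. We claim that every non-zero $y\in\{0,\pm1\}^J$ satisfies
\begin{equation}\label{eqanti}
\Pr\big(u(\zeta)\cdot y=0\big)\le6/R.
\end{equation}
We may assume that $y_i=1$ for some $i$. The vector $\sum y_jv_j$ is primitive in $\Lb$. So the scalar products of $y$ with the basis of $\Gamma$ are coprime integers. Let $g\le n^7$ be the largest of their absolute values. Modulo $g$, the number $1$ is a sum of fewer than $g$ of them. Hence they satisfy a B\'ezout relation with coefficients of weight at most $2g$. This gives $\gamma\in\Gamma$ with $\gamma\cdot y=1$ and $|\gamma|\le2n^{13}$.

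For an integer $m\in[1,R]$ we have $\xi(m\ve_i)\cdot y=m$. Round $\xi(m\ve_i)$ to a point of $\Gamma$ by means of $\Pi$. Then correct its scalar product with $y$ by adding at most $n^8$ copies of $\pm\gamma$. We obtain $\gamma_m\in\Gamma$ such that
$$\gamma_m\cdot y=m\quad\text{and}\quad|\gamma_m-\xi(m\ve_i)|\le n^{22}\le R/2n.$$
Let $\cB_y$ be the part of $\cB$ where $u(\zeta)\cdot y=0$. On $\cB_y+\gamma_m$ we have $u(\zeta)\cdot y=m$, so these $R$ translates are disjoint. They lie in $(1+1/n)\cB'$, where $\cB'$ is defined like $\cB$ but with $|t_i|\le2R$ for the single subscript $i$. The volume of this body is at most $2e$ times that of $\cB$. This proves \eqref{eqanti}.

Now fix $R$ distinct vectors of weight $25$ in $\{0,1\}^J$. By \eqref{eqanti}, the expected number of ordered pairs of them having the same scalar product with $u(\zeta)$ is at most $7R$. Choose $\zeta$ for which this number is at most $7R$. The Cauchy--Schwarz inequality then gives at least $R/7$ distinct values.
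\end{proof}

\subsection{End of the proof}
Fix $u$ as in Lemma~\ref{lemvalues}, and put $U=|u|$. Enlarge $J$ to a set $J'$ by adding a subscript $j_0$ with $|u_{j_0}|=U$, and then $O(\log n)$ further subscripts, so that the $u_j$ with $j\in J'$ are coprime.

\begin{lemma}\label{lemall}
Every integer in $[-2U,2U]$ is of the form $u\cdot y$ for some $y\in\Z^{J'}$ of weight $O(1)$.
\end{lemma}

\begin{proof}
Let $X\subset\Z/U\Z$ be the set of classes of the $u\cdot y$, for $y\in\Z^{J'}$ of weight at most $25$. This set is symmetric, contains $0$, and generates the group. The values given by Lemma~\ref{lemvalues} lie in $[-25U,25U]$, so that $|X|\ge R/(7\cdot51)\ge U/1071$.

Let $x_0,\dots,x_d$ be a shortest path between two points in the Cayley graph of $X$. The sets $x_0+X$, $x_3+X$, $x_6+X,\dots$ are disjoint, so that $d=O(1)$. Hence every class modulo $U$ contains some $u\cdot y$ with $y\in\Z^{J'}$ of weight $O(1)$. Such a value is $O(U)$. It remains to correct $y$ by a bounded multiple of $\ve_{j_0}$.
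\end{proof}

The last step uses digit expansions, as in the constructions of short bases by Ajtai \cite{Aj} and by Micciancio and Peikert \cite{MP}.

\begin{proof}[Proof of Proposition~\ref{proplast}]
Put $B=\lceil\sqrt n\,\rceil$, so that $U<B^{49}$. Let $1=m_1<m_2<\dots<m_h$ be the integers $dB^i\le U$ with $1\le d<B$ and $i\ge0$. Then $h\le49B$. Each $m_l$ with $l>1$ is a sum $m_{l'}+m_{l''}$ of two earlier terms. Each integer in $[0,U]$ is a sum of at most $49$ of the $m_l$.

Choose distinct subscripts $j_1,\dots,j_h$ outside $J'$. We modify the canonical basis of $\Z^{n+1}$ by three unimodular changes.
\begin{enumerate}
\item Using Lemma~\ref{lemall}, add to each $\ve_{j_l}$ a vector of $\Z^{J'}$ of weight $O(1)$, so as to obtain a vector $w_l$ with $u\cdot w_l=m_l$.
\item Add to each of the other $\ve_j$ at most $49$ vectors $\pm w_l$, so as to bring it into $u^\perp$.
\item For $l>1$, replace $w_l$ by $w_l-w_{l'}-w_{l''}$, which lies in $u^\perp$.
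\end{enumerate}
The resulting basis consists of $w_1$ and of $n$ vectors of $u^\perp$ of weight $O(1)$. Since $u\cdot w_1=1$, these $n$ vectors form a basis of $\Z^{n+1}\cap u^\perp$.
\end{proof}

This completes the proofs of Theorems~\ref{thB} and~\ref{thC}.

\section{Complements}\label{seccompl}

\subsection{2-elementary quotients}
Let $\Lb'$ be generated by a frame $(e_i)$ of successive minima of a Euclidean lattice $\Lb$. For $4\le n\le8$, the maximum of $Q_b$ is attained with $\Lb/\Lb'$ $2$-elementary, and Martinet \cite{Ma} conjectured that this remains true up to $n=12$. It cannot remain true for large $n$.

Indeed, let $r$ be the codimension of the binary code attached to such a quotient. Put this code in reduced echelon form, with the pivot of each word at its last non-zero position. The word with pivot $i$ has weight at most $r+1$. A suitable choice of signs lifts it to a vector of norm at most $\frac{r+1}4N(e_i)$. These lifts and the $r$ remaining vectors $e_j$ form a basis. Hence
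$$Q_b(\Lb)^{1/n}\le\max_{0\le r\le n}\Big(\frac{r+1}4\Big)^{1-r/n}=O\Big(\frac n{\log n}\Big),$$
which is of smaller order than $n/4^{\log^*n}$.

\subsection{Polytopes}
Theorem~\ref{thC} contains a statement in which no metric appears. If a finite set $S$ generates $\Z^n$, then the convex hull of $S\cup(-S)$, dilated by a factor $O(\log n/\log\log n)$, contains a basis of $\Z^n$. The order of this factor cannot be lowered.

\subsection{Open questions}
Our constants are far from optimal, and the results say nothing about small dimensions. In particular they do not decide whether the exact maxima of $Q_b$ and $Q_g$ are attained on well-rounded lattices. By Theorem~\ref{thB}, we have $(H_b/H_g)^{1/n}=O(\log n/\log\log n)$ for lattices generated by their minimal vectors. We do not know whether this bound holds for all lattices.

\begin{thebibliography}{DGM}

\bibitem[Aj]{Aj} M. Ajtai, \emph{Generating hard instances of the short basis problem}, ICALP 1999, Lecture Notes in Comput. Sci. 1644, 1--9.

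\bibitem[AK]{AK} E. F. Assmus, Jr. and J. D. Key, \emph{Designs and their codes}, Cambridge University Press, 1992.

\bibitem[Ba]{Ba} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. 296 (1993), 625--635.

\bibitem[BS]{BS} E. S. Barnes and N. J. A. Sloane, \emph{New lattice packings of spheres}, Canad. J. Math. 35 (1983), 117--130.

\bibitem[Ca]{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem[CS]{CS} J. H. Conway and N. J. A. Sloane, \emph{A lattice without a basis of minimal vectors}, Mathematika 42 (1995), 175--177.

\bibitem[DGM]{DGM} P. Delsarte, J.-M. Goethals and F. J. MacWilliams, \emph{On generalized Reed--Muller codes and their relatives}, Information and Control 16 (1970), 403--442.

\bibitem[FW]{FW} S. Floyd and M. Warmuth, \emph{Sample compression, learnability, and the Vapnik--Chervonenkis dimension}, Machine Learning 21 (1995), 269--304.

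\bibitem[Iw]{Iw} H. Iwaniec, \emph{On the problem of Jacobsthal}, Demonstratio Math. 11 (1978), 225--231.

\bibitem[LLS]{LLS} J. C. Lagarias, H. W. Lenstra, Jr. and C. P. Schnorr, \emph{Korkin--Zolotarev bases and successive minima of a lattice and its reciprocal lattice}, Combinatorica 10 (1990), 333--348.

\bibitem[Li]{Li} Z. Li, \emph{Orthogonality defects of HKZ-reduced bases}, arXiv:2608.22943.

\bibitem[Ma]{Ma} J. Martinet, \emph{Hermite versus Minkowski}, arXiv:1403.1457.

\bibitem[MS]{MS} J. Martinet and A. Sch\"urmann, \emph{Bases of minimal vectors in lattices, III}, Int. J. Number Theory 8 (2012), 551--567.

\bibitem[MP]{MP} D. Micciancio and C. Peikert, \emph{Trapdoors for lattices: simpler, tighter, faster, smaller}, Eurocrypt 2012, Lecture Notes in Comput. Sci. 7237, 700--718.

\bibitem[Re]{Re} S. Regavim, \emph{Minkowski bases, Korkin--Zolotarev bases and successive minima}, arXiv:2106.03183.

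\bibitem[SS]{SS} M. Sipser and D. A. Spielman, \emph{Expander codes}, IEEE Trans. Inform. Theory 42 (1996), 1710--1722.

\end{thebibliography}

\end{document}
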